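\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Lee--Yang circle as a natural boundary]{The Lee--Yang circle as a natural boundary\\ in the low-temperature Ising model}
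\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the free energy of the Ising model on $\Z^d$, $d\ge 2$, has no analytic continuation through any point of the Lee--Yang circle, for all low temperatures outside a set of zero capacity. The density of Lee--Yang zeros is then smooth but nowhere analytic. In the plane the result extends to the whole range of temperatures below the critical one, on an arc around the transition point. At these temperatures the continuation into the metastable region predicted by Langer's droplet theory therefore does not exist on the lattice.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Ising model in a magnetic field and the Lee--Yang zeros.}
Consider the nearest-neighbour Ising model in a finite set $\Lambda\subset\Z^d$, $d\ge2$, with plus spins outside $\Lambda$. A configuration is determined by its set $A$ of minus spins. Up to an explicit factor, the partition function at inverse temperature $\beta$ and magnetic field $h$ is
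\[
Z_\Lambda(x,z)=\sum_{A\subset\Lambda}x^{|\pa A|}z^{|A|},\qquad x=e^{-2\beta},\quad z=e^{-2\beta h},
\]
where $|\pa A|$ counts the edges joining $A$ to its complement. For $d=2$ the critical point is $x_c=\sqrt2-1$, and the ordered phase is $x<x_c$. By the theorem of Lee and Yang \cite{LY}, for $0\le x<1$ the polynomial $Z_\Lambda(x,\cdot)$ has no zeros in the open unit disc, and the limit along cubes
\begin{equation}\label{eq:f}
f(x,z):=\lim_{\Lambda\uparrow\Z^d}\frac{\log Z_\Lambda(x,z)}{|\Lambda|}=\int\log(1-z/\zeta)\,d\mu_x(\zeta),\qquad |z|<1,
\end{equation}
is holomorphic there. We call $f$ the free energy. The probability measure $\mu_x$ lives on the unit circle and is the limiting distribution of the \emph{Lee--Yang zeros}.

Below the critical temperature, $z=1$ is a point of first-order transition. A basic question in the theory of condensation is whether $f(x,\cdot)$ can be continued to $|z|>1$, where it would describe the metastable plus phase. The droplet theory of Andreev, Fisher and Langer \cite{An,Fi,La} makes two predictions. The first is that $z=1$ is an essential singularity. The second, which underlies Langer's theory of nucleation, is that $f$ can be continued \emph{around} this point, across the circle, up to a cut along the ray $z>1$. The jump on the cut is then related to the decay rate of the metastable state.

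The first prediction was proved at low temperature by Isakov \cite{Is}, and for general two-phase lattice models by Friedli and Pfister \cite{FP}. These theorems concern the single point $z=1$ and are compatible with the second prediction. Away from that point, Biskup, Borgs, Chayes, Kleinwaks and Koteck\'y \cite{BBCKK} located the zeros at low temperature and obtained a differentiable density for them. To our knowledge, it has remained unknown whether $f$ continues through any other point of the circle in the ordered phase.

The question is also prominent in the plane, where much more is known in zero field. Chelkak and Izyurov \cite{CI} accessed multi-spin correlations at $x_c$ by attaching signs to contours, according to how they lift to a double cover. This led to the conformal covariance of these correlations \cite{CHI} and to the scaling limit in a magnetic field \cite{CGN}. The free energy is the generating function of the spin correlations summed over positions. Fonseca and Zamolodchikov \cite{FZ} described its analytic structure in the scaling limit, taking Langer's cut as an assumption. How this picture fits with the singularities of the lattice model is discussed in \cite{AJJMM}.

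\subsection{The natural boundary and the motion of zeros.}
We show that the second prediction fails on the lattice. Recall that a set is \emph{polar} if it has zero logarithmic capacity. Such a set has Hausdorff dimension zero.

\begin{thmintro}\label{thm:A}
For each $d\ge2$ there exist $x_d>0$ and a polar set $\cE_d$ such that, for every $x\in(0,x_d)\setminus\cE_d$, the unit circle is a natural boundary of $f(x,\cdot)$. For these $x$, the measure $\mu_x$ has a positive $C^\infty$ density which is real-analytic at no point.
\end{thmintro}

In the plane we reach temperatures arbitrarily close to the critical one.

\begin{thmintro}\label{thm:B}
Let $d=2$ and $0<x_1<x_c$. There exist $\theta_1>0$ and a polar set $\cE$ such that, for every $x\in(0,x_1]\setminus\cE$, the function $f(x,\cdot)$ has no analytic continuation through any point of the arc $\{e^{i\theta}:|\theta|<\theta_1\}$.
\end{thmintro}

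If the continuation is required to be analytic in the temperature as well, no temperature has to be excluded.

\begin{corintro}\label{cor:C}
Suppose that $0<x<x_d$ and $\theta\in\R$, or that $d=2$, $0<x<x_1$ and $|\theta|<\theta_1$. Then $f$ does not extend to a function holomorphic in both variables near $(x,e^{i\theta})$.
\end{corintro}

We do not know whether the exceptional sets are empty. We also claim nothing about the scaling limit, in which the singularities may disappear. What Theorem~\ref{thm:B} shows is that the analyticity assumed in \cite{FZ} cannot simply be inherited from the lattice.

On the circle, the model is a gas of contours whose weights are the zero-field ones multiplied by phases; the signs of \cite{CI} appear at $z=-1$ (Remark~\ref{rem:signs}). We do not try to estimate the resulting oscillating sums at a fixed temperature. Instead we study the \emph{quantiles} of $\mu_x$: the number $Q(x,\tau)$ is the angle up to which a fraction $\tau/2\pi$ of the zeros has been counted. The proof has three steps.
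\begin{itemize}
\item For fixed $\tau$, the quantile is holomorphic in $x$, in a complex neighbourhood that contains $x=0$ and does not depend on $\tau$.
\item Consequently, if $Q(x,\cdot)$ is analytic somewhere for a non-polar set of $x$, this analyticity propagates to $x=0$.
\item At $x=0$ it is ruled out by cubic droplets. They put the frequency $L^d$ into the Taylor coefficient of order $2dL^{d-1}$.
\end{itemize}

Several ingredients have earlier sources. The induction over contours in shrinking complex neighbourhoods follows \cite{Is,FP}, where the neighbourhoods are centred at the transition point. The curves traced by the zeros as the temperature varies were studied on a hierarchical lattice by Bleher, Lyubich and Roeder \cite{BLR}. The second step is Bernstein's argument for separately analytic functions, see \cite{Si}. The dominance of square droplets for $|z|>1$ is known for lattice polygons \cite{PO}, and Luo and Tian \cite{LT1,LT2} recently used droplets to obstruct Onsager-type solutions and algebraic differential equations in a nonzero field. The coarse-grained expansion behind Theorem~\ref{thm:B} is in the spirit of Ott \cite{Ott}.

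\subsection{Organization of the paper}
Section~\ref{sec:notation} sets up contours and their weights. Section~\ref{sec:quantiles} introduces the quantiles, states the two main results about them (Theorems~\ref{thm:motion} and~\ref{thm:nowhere}), and deduces the statements above. These two results are proved in Section~\ref{sec:proof}. Section~\ref{sec:planar} provides the estimate needed for the planar model up to the critical point. Section~\ref{sec:explicit} computes the highest frequencies in the expansion of the quantiles at $x=0$.

\section{Notation and conventions}\label{sec:notation}

\subsection{Contour notation.}
Let $\square_v$ be the closed unit cube centred at $v\in\Z^d$. Its $(d-1)$-dimensional faces are called \emph{plaquettes}. For finite $A\subset\Z^d$, we view $\pa A$ as the set of plaquettes separating $A$ from its complement. The isoperimetric inequality reads
\begin{equation}\label{eq:iso}
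|A|\le D(|\pa A|),\qquad D(n):=(n/2d)^{d/(d-1)},
\end{equation}
with equality for cubes.

A \emph{contour} is a nonempty set $\gamma=\pa A_\gamma$, with $A_\gamma$ finite, whose plaquettes have a connected union. Contours are \emph{compatible} if they are disjoint as subsets of $\R^d$. Let $V_\gamma\supset A_\gamma$ be the set of sites in the bounded components of $\R^d\setminus\gamma$. Since $\pa V_\gamma\subset\gamma$, we have $|\gamma|\ge|V_\gamma|^{1/2}$. Put
\[
\Lambda_\gamma:=\{v\in A_\gamma:\square_v\cap\gamma=\emptyset\},\qquad
\Lambda'_\gamma:=\{v\in V_\gamma\setminus A_\gamma:\square_v\cap\gamma=\emptyset\}.
\]
Then $|\Lambda_\gamma|<|V_\gamma|$, and $|A_\gamma\setminus\Lambda_\gamma|+|\pa\Lambda_\gamma|\le C|\gamma|$ with $C=C(d)$.

A \emph{discrete domain} is a finite set $\Lambda\subset\Z^d$ with connected complement. Cubes are discrete domains. So are $\Lambda_\gamma$ and $\Lambda'_\gamma$, because the sites whose cubes touch $\gamma$ form a connected set. A contour is \emph{in} $\Lambda$ if $V_\gamma\subset\Lambda$. Splitting $\pa A$ into components gives a bijection between the subsets $A$ of a discrete domain and the compatible families of contours in it.

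\subsection{Ising model notation.}
We write $m(x)$ for the spontaneous magnetization, so that $m(0)=1$. If $\E_\Lambda$ denotes the expectation with weights $x^{|\pa A|}$, then $\E_\Lambda|A|/|\Lambda|\to(1-m(x))/2$ along cubes.

A \emph{weight} is a translation-invariant complex function $w$ on contours. For a discrete domain $\Lambda$, set
\[
\Xi_\Lambda(w):=\sum_{\Gamma}\prod_{\gamma\in\Gamma}w(\gamma),
\]
where the sum is over compatible families in $\Lambda$. The zero-field weight is $w^x(\gamma):=x^{|\gamma|}$. In a field we use the weight $W(x,z)$ with values
\begin{equation}\label{eq:W}
W_\gamma(x,z):=x^{|\gamma|}z^{|A_\gamma|}\,\frac{Z_{\Lambda_\gamma}(x,1/z)}{Z_{\Lambda_\gamma}(x,z)}.
\end{equation}

\begin{lemma}\label{lem:W}
(i) For every discrete domain, $Z_\Lambda(x,z)=\Xi_\Lambda(W(x,z))$ as rational functions.

(ii) If $0\le x<1$, then $W_\gamma(x,\cdot)$ is continuous in the closed unit disc, and $|W_\gamma(x,z)|\le x^{|\gamma|}$ there.
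\end{lemma}

\begin{proof}
Fix the external contours of a configuration and sum over the others. Each external contour contributes $x^{|\gamma|}z^{|A_\gamma|}Z_{\Lambda_\gamma}(x,1/z)Z_{\Lambda'_\gamma}(x,z)$ to $Z_\Lambda$, and $W_\gamma\,\Xi_{\Lambda_\gamma}\Xi_{\Lambda'_\gamma}$ to $\Xi_\Lambda$. This gives (i) by induction on $|\Lambda|$. For (ii), the real polynomial $Z_\Lambda(x,\cdot)$ has no zeros in the open disc, so $z^{|\Lambda|}Z_\Lambda(x,1/z)/Z_\Lambda(x,z)$ is a finite Blaschke product.
\end{proof}

\begin{rem}\label{rem:signs}
At $z=-1$ we get $W_\gamma=(-1)^{|A_\gamma|}x^{|\gamma|}$. For a planar loop, this is the sign assigned in \cite{CI} by the double cover that branches around every face.
\end{rem}

We use the cluster expansion in the following form (\cite{KP}, \cite[Chapter~5]{FV}). Let polymers be finite connected sets in a graph of bounded degree, two of them being incompatible when they overlap or are adjacent. Suppose that their activities satisfy $|\zeta(X)|\le\eta^{|X|}$, where $\eta$ is small enough in terms of the degree. Then the partition function of any finite collection of polymers is nonzero, and its logarithm is a sum $\sum_{\mathcal C}\psi(\mathcal C)$ over clusters. Here $\psi(\mathcal C)$ is the product of the activities in $\mathcal C$ times a combinatorial coefficient, which equals $1$ for a single polymer. Moreover, for every vertex $p$,
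\begin{equation}\label{eq:KP}
\sum_{\mathcal C\ni p}|\psi(\mathcal C)|\,e^{\|\mathcal C\|}\le1,
\end{equation}
where $\|\mathcal C\|$ is the total size of the polymers of $\mathcal C$.

\section{Contour gases and quantiles of the zeros}\label{sec:quantiles}

\subsection{Regular temperatures.}
We need the zero-field contour gas to tolerate small complex changes of all its weights at once. Given $y>0$, let $\|w\|:=\sup_\gamma|w(\gamma)|\,y^{-|\gamma|}$.

\begin{definition}\label{def:reg}
A point $x_0\in[0,1)$ is {\bf regular} if $m(x_0)>0$ and there exist $y\in(x_0,1)$, $\rho>0$, $C>0$ and a function $g$ on the ball $B:=\{w:\|w-w^{x_0}\|<\rho\}$ with the following properties. For every discrete domain $\Lambda$, the function $\Xi_\Lambda$ has no zeros in $B$, and for all $w,w'\in B$,
\begin{align}
|g(w)-g(w')|&\le C\|w-w'\|,\label{eq:reg1}\\
\bigl|\log\Xi_\Lambda(w)-\log\Xi_\Lambda(w')-|\Lambda|(g(w)-g(w'))\bigr|&\le C\|w-w'\|\,|\pa\Lambda|.\label{eq:reg2}
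\end{align}
Here $\log\Xi_\Lambda$ is the branch on $B$ that is real at $w^{x_0}$.
\end{definition}

\begin{rem}\label{rem:reg}
(i) We fix the additive constant in $g$ so that $g=\lim|\Lambda|^{-1}\log\Xi_\Lambda$ along cubes. The limit is uniform on $B$. Hence $g$ is holomorphic and $g(\overline w)=\overline{g(w)}$.

(ii) It is enough to check \eqref{eq:reg1} and \eqref{eq:reg2} for $w'=w^{x_0}$, with $\|w-w'\|$ replaced by $1$. Cauchy's estimate then gives the stated bounds on a ball of half the radius.
\end{rem}

\begin{proposition}\label{prop:zero}
For every $d\ge2$, the point $x_0=0$ is regular.
\end{proposition}

\begin{proof}
Take $y$ small and $\rho=1$, and apply the cluster expansion to contours. Put $V_{\mathcal C}:=\bigcup_{\gamma\in\mathcal C}V_\gamma$ and
\begin{equation}\label{eq:g}
g(w):=\sum_{\mathcal C:\,0\in V_{\mathcal C}}\frac{\psi(\mathcal C)}{|V_{\mathcal C}|}=\sum_{\mathcal C\ \text{modulo translations}}\psi(\mathcal C).
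\end{equation}
Since $|V_{\mathcal C}|\le\|\mathcal C\|^2$, \eqref{eq:KP} bounds $\sum_{0\in V_{\mathcal C}}|\psi(\mathcal C)|$ by a constant. The difference $\log\Xi_\Lambda-|\Lambda|g$ involves only clusters for which $V_{\mathcal C}$ meets both $\Lambda$ and its complement. Such a set contains a site within bounded distance of $\pa\Lambda$, so the difference is $O(|\pa\Lambda|)$.
\end{proof}

\begin{proposition}\label{prop:planar}
For $d=2$, every $x_0\in(0,x_c)$ is regular.
\end{proposition}

\begin{proof}
See Section~\ref{sec:planar}.
\end{proof}

\subsection{Quantiles and their dependence on the temperature.}
For $0\le x<1$ and real $\theta$, put
\[
\Theta(x,\theta):=\lim_{r\uparrow1}\bigl[\theta-2\Im f(x,re^{i\theta})\bigr]
\]
whenever the limit exists. By \eqref{eq:f}, the $\theta$-derivative of the expression in brackets is the Poisson integral of $\mu_x$. Thus $\Theta(x,\cdot)$ is non-decreasing, $\Theta(x,0)=0$, and $\Theta(x,\cdot)/2\pi$ is the distribution function of $\mu_x$ wherever it is continuous.

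\begin{definition}\label{def:Q}
A real number $\theta$ is the {\bf quantile} $Q(x,\tau)$ if $\Theta(x,\theta)=\tau$, the function $f(x,\cdot)$ extends continuously to an arc around $e^{i\theta}$, and $\Theta(x,\cdot)$ is $C^\infty$ with positive derivative near $\theta$.
\end{definition}

By monotonicity there is at most one such $\theta$.

\begin{theorem}\label{thm:motion}
Let $x_0$ be regular, let $\tau_0\in\R$, and assume that $x_0=0$ or $\tau_0=0$. There exist a disc $U\subset\C$ centred at $x_0$ and an open interval $I\ni\tau_0$ such that $Q(x,\tau)$ exists for all $x\in U\cap[0,1)$ and $\tau\in I$. Moreover, $Q$ extends to a bounded continuous function on $U\times I$ that is holomorphic in $x$.
\end{theorem}

\begin{proof}
See Section~\ref{sec:proof}.
\end{proof}

\begin{corollary}\label{cor:motion}
The quantiles exist and extend to a continuous function, holomorphic in $x$ and with $Q(x,\tau)-\tau$ bounded, on each of the following sets $\cU\times I$:
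\begin{itemize}
\item[(i)] for $d\ge2$: $\cU=\{|x|<2x_d\}$ with some $x_d>0$, and $I=\R$;
\item[(ii)] for $d=2$ and $0<x_1<x_c$: some bounded connected open set $\cU\supset[0,x_1]$, and some open interval $I\ni0$.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:motion} at finitely many points of the compact set $\{0\}\times[0,2\pi]$ in case (i), and of $[0,x_1]\times\{0\}$ in case (ii). On overlaps, the extensions agree for real $x\ge0$ by uniqueness of the quantile, and hence everywhere. In case (i), use also that $Q(x,\tau+2\pi)=Q(x,\tau)+2\pi$.
\end{proof}

Since $Q(0,\tau)=\tau$, case (i) gives an expansion
\begin{equation}\label{eq:Taylor}
Q(x,\tau)=\tau+\sum_{n\ge1}x^nQ_n(\tau),\qquad |Q_n(\tau)|\le C^n\quad\text{for all }\tau\in\R.
\end{equation}

\begin{proposition}\label{prop:top}
Each $Q_n$ is a trigonometric polynomial of degree at most $D(n)$. If $n=2dL^{d-1}$ with an integer $L\ge1$, so that $D(n)=L^d$, then the coefficient of $e^{iL^d\tau}$ in $Q_n$ has modulus at least $1$.
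\end{proposition}

\begin{proof}
See Section~\ref{sec:explicit}.
\end{proof}

\begin{theorem}\label{thm:nowhere}
Let $\cU\times I$ be as in Corollary~\ref{cor:motion}, with $x_1:=x_d$ in case (i). The set of $x\in[0,x_1]$ for which $Q(x,\cdot)$ is real-analytic at some point of $I$ is polar.
\end{theorem}

\begin{proof}
See Section~\ref{sec:proof}.
\end{proof}

\begin{proof}[{\bf Proof of Theorems~\ref{thm:A}, \ref{thm:B} and Corollary~\ref{cor:C}}]
Let $\theta=Q(x,\tau)$ with $\tau\in I$. Suppose that $f(x,\cdot)$ continues through $e^{i\theta}$, or that the density of $\mu_x$ is analytic there. Then $\Theta(x,\cdot)$ is real-analytic at $\theta$. Its derivative is positive, so its inverse $Q(x,\cdot)$ is real-analytic at $\tau$. Hence $x$ belongs to the polar set of Theorem~\ref{thm:nowhere}.

In case (i), $Q(x,\cdot)$ maps $\R$ onto $\R$, and Theorem~\ref{thm:A} follows. In case (ii), $Q(x,0)=0$, and $Q$ is continuous and strictly increasing in $\tau$. By compactness, $Q(x,I)$ contains a fixed interval $(-\theta_1,\theta_1)$ for all $x\in[0,x_1]$, which gives Theorem~\ref{thm:B}. Finally, a continuation in two variables would make a whole interval of temperatures exceptional, and an interval is not polar.
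\end{proof}

\section{Proof of the main theorems on quantiles}\label{sec:proof}

We begin with Theorem~\ref{thm:motion}. For complex $x$, the two phases no longer coexist on the unit circle, and the position of the coexistence curve is not known in advance. We therefore add the contours in order of increasing volume, and correct the position of the quantile at each step.

Fix $x_0,\tau_0$ as in the theorem, and let $y,\rho,g$ be given by Definition~\ref{def:reg}. Write $m:=m(x_0)$. Choose $b\in(x_0,y)$ and put $\lambda:=b/y<1$. For complex $x$ and $\theta$, define the truncated weight
\[
w_n(x,\theta)(\gamma):=\begin{cases}W_\gamma(x,e^{i\theta}),&|V_\gamma|\le n,\\ x_0^{|\gamma|},&|V_\gamma|>n.\end{cases}
\]
We say that $w_n$ is \emph{defined} at $(x,\theta)$ if the denominators in \eqref{eq:W} are nonzero for all $\gamma$ with $|V_\gamma|\le n$. When $w_n(x,\pm\theta)$ are defined and lie in $B$, set
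\[
\Theta_n(x,\theta):=\theta+i\bigl[g(w_n(x,\theta))-g(w_n(x,-\theta))\bigr].
\]
This function is holomorphic in both variables. The first lemma says that the next contours have small weights wherever $\Theta_n$ is almost real.

\begin{lemma}\label{lem:step}
There is $\ve\in(0,\min\{\rho,b-x_0\})$ with the following property. Suppose that $w_n(x,\pm\theta)$ are defined, and that
\[
\|w_n(x,\pm\theta)-w^{x_0}\|\le\ve,\quad |x-x_0|\le\ve,\quad|\Im\theta|\le\ve,\quad n\,|\Im\Theta_n(x,\theta)|\le\ve.
\]
Then $w_{n+1}(x,\pm\theta)$ are defined, and $|W_\gamma(x,e^{\pm i\theta})|\le b^{|\gamma|}$ whenever $|V_\gamma|=n+1$.
\end{lemma}

\begin{proof}
Let $|V_\gamma|=n+1$. Then $|\Lambda_\gamma|\le n$, so Lemma~\ref{lem:W}(i) gives
\[
Z_{\Lambda_\gamma}(x,e^{\pm i\theta})=\Xi_{\Lambda_\gamma}(w_n(x,\pm\theta))\ne0.
\]
By \eqref{eq:reg2},
\[
W_\gamma(x,e^{\pm i\theta})=x^{|\gamma|}\exp\Bigl(\pm\bigl[\,i\theta\,|A_\gamma\setminus\Lambda_\gamma|+i\,|\Lambda_\gamma|\,\Theta_n(x,\theta)+R\,\bigr]\Bigr),
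\]
where $|R|\le2C\ve|\pa\Lambda_\gamma|$. The modulus is thus at most $((x_0+\ve)e^{C'\ve})^{|\gamma|}$, with $C'$ independent of $n$ and $\ve$. It remains to choose $\ve$ so that $(x_0+\ve)e^{C'\ve}\le b$.
\end{proof}

The second lemma starts the induction. Put $r_n:=n^{-3}$.

\begin{lemma}\label{lem:start}
For large $N$, the weights $w_N(x_0,\pm\theta)$ are defined on the disc $|\theta-\tau_0|\le3r_N$, and $\Theta_N(x_0,\tau_0)=\tau_0$. Uniformly on this disc, as $N\to\infty$,
\[
\|w_N(x_0,\pm\theta)-w^{x_0}\|\to0,\qquad \pa_\theta\Theta_N(x_0,\theta)\to m.
\]
\end{lemma}

\begin{proof}
If $x_0=0$, then $w_N(0,\theta)=0$ and $\Theta_N(0,\theta)=\theta$, so there is nothing to prove. Let $x_0>0$ and $\tau_0=0$. For $|\Lambda|\le N$ and $|\theta|\le c/N$, with $c$ small,
\[
Z_\Lambda(x_0,e^{i\theta})/Z_\Lambda(x_0,1)=\E_\Lambda e^{i\theta|A|}=1+O(N|\theta|).
\]
Hence $\|w_N(x_0,\theta)-w^{x_0}\|=O(N|\theta|)$. After decreasing $c$, the function $\Theta_N(x_0,\cdot)$ is defined and uniformly bounded for $|\theta|\le c/N$. Its second derivative is then $O(N^2)$ on half of that disc. So its first derivative varies by $O(1/N)$ on $|\theta|\le3r_N$, and it suffices to consider $\theta=0$.

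Let $\dot w_N:=\pa_\theta w_N(x_0,0)$. For $|V_\gamma|\le N$ we have
\[
\dot w_N(\gamma)=ix_0^{|\gamma|}\bigl(|A_\gamma|-2\E_{\Lambda_\gamma}|A|\bigr)=O\bigl(|\gamma|^2x_0^{|\gamma|}\bigr).
\]
Since $x_0<y$, the sequence $\dot w_N$ converges in norm to a weight $\dot w$. Let $g'$ be the differential of $g$ at $w^{x_0}$. Take a cube $\Lambda$ and $N\ge|\Lambda|$, and apply \eqref{eq:reg2} to $w_N(x_0,\theta)$ and $w^{x_0}$. Letting $\theta\to0$ and then $N\to\infty$, we get
\[
\bigl|\,i\,\E_\Lambda|A|-|\Lambda|\,g'(\dot w)\bigr|\le C\|\dot w\|\,|\pa\Lambda|.
\]
Therefore $g'(\dot w)=i(1-m)/2$, and $\pa_\theta\Theta_N(x_0,0)=1+2i\,g'(\dot w_N)\to m$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:motion}}]
\emph{The induction.} Put $s_n:=\frac12(r_n-r_{n+1})$ and $e_n:=4C\lambda^{\sqrt n}$, with $C$ from \eqref{eq:reg1}. Take $N$ so large that
\[
3Nr_N\le\ve,\qquad 2\lambda^{\sqrt N}\le\ve,\qquad \sum_{k\ge N}k^{-2}\le\frac m4,
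\]
that $e_n<\frac m2s_n$ and $e_n\le n^{-2}s_n$ for all $n\ge N$, and that the two errors in Lemma~\ref{lem:start} are less than $\ve$ and $m/4$, respectively.

By continuity we can then choose $U$, of radius at most $\ve$, and $I$ so that the following holds. For $x\in U$ and $|\theta-\tau_0|\le3r_N$,
\begin{equation}\label{eq:init}
\|w_N(x,\pm\theta)-w^{x_0}\|\le\ve,\qquad|\pa_\theta\Theta_N(x,\theta)-m|\le m/4.
\end{equation}
In addition, for $\tau\in I$ the equation $\Theta_N(x,\theta)=\tau$ has a solution $\theta_N(x,\tau)$ with $|\theta_N-\tau_0|<r_N$. This solution is unique by \eqref{eq:init}.

Fix $(x,\tau)\in U\times I$. We construct points $\theta_n$, $n\ge N$, such that the discs $\Delta_n:=\{|\theta-\theta_n|<r_n\}$ are nested and the following holds on $\Delta_n$:
\begin{itemize}
\item[(a)] $w_n(x,\pm\theta)$ are defined, and $|W_\gamma(x,e^{\pm i\theta})|\le b^{|\gamma|}$ if $N<|V_\gamma|\le n$;
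\item[(b)] $\Theta_n(x,\theta_n)=\tau$, and $|\pa_\theta\Theta_n-m|\le\frac m4+\sum_{k=N}^{n-1}k^{-2}\le\frac m2$.
\end{itemize}
This is true for $n=N$. Assume it for some $n\ge N$. By (a) and \eqref{eq:init}, we have $\|w_n(x,\pm\theta)-w^{x_0}\|\le\ve$ on $\Delta_n$. By (b), we have $|\Im\Theta_n|\le|\Theta_n-\tau|\le2r_n$ there. So Lemma~\ref{lem:step} applies and gives (a) for $n+1$ on all of $\Delta_n$. In particular, $w_{n+1}(x,\pm\theta)\in B$ and $\|w_{n+1}-w_n\|\le2\lambda^{\sqrt n}$. By \eqref{eq:reg1},
\begin{equation}\label{eq:incr}
|\Theta_{n+1}-\Theta_n|\le e_n\quad\text{on }\Delta_n.
\end{equation}
Also by (b), $|\Theta_n(x,\theta)-\tau|\ge\frac m2|\theta-\theta_n|$ on $\Delta_n$. By Rouch\'e's theorem, $\Theta_{n+1}-\tau$ has exactly one zero $\theta_{n+1}$ with $|\theta_{n+1}-\theta_n|<s_n$. The disc $\Delta_{n+1}$ lies at distance at least $s_n$ from $\pa\Delta_n$. Hence \eqref{eq:incr} and Cauchy's estimate give (b) for $n+1$.

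By uniqueness and the implicit function theorem, each $\theta_n$ is continuous on $U\times I$ and holomorphic in $x$. The same holds for the uniform limit $\theta_\infty$, which satisfies $|\theta_\infty-\theta_n|\le r_n/2$ and is bounded.

\smallskip
\emph{Real temperatures.} Let $x\in U\cap[0,1)$. Then $\Theta_n(x,\overline\theta)=\overline{\Theta_n(x,\theta)}$, so all the $\theta_n$ are real by uniqueness. Consider the half-disc $|\theta-\tau_0|<3r_N$, $\Im\theta\ge0$. By Lemma~\ref{lem:W}(ii) and \eqref{eq:init}, the weight $W(x,e^{i\theta})$ lies in $B$ on this half-disc, and it is the uniform limit of $w_n(x,\theta)$ in norm. Lemma~\ref{lem:W}(i) now gives
\begin{equation}\label{eq:f=g}
f(x,e^{i\theta})=g(W(x,e^{i\theta}))\qquad\text{for }\Im\theta>0.
\end{equation}
The branches of the logarithms used on the two sides agree. Indeed, if $\tau_0=0$, both are real for imaginary $\theta$. If $x_0=0$, then $W(x,z)\in B$ in the whole unit disc once $U$ is small, and both vanish at $z=0$.

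It follows that $f(x,\cdot)$ extends continuously to the arc $|\theta-\tau_0|<3r_N$, and that $\Theta_n(x,\cdot)\to\Theta(x,\cdot)$ uniformly on it. Hence $\Theta(x,\theta_\infty(x,\tau))=\tau$. The map $\theta_\infty(x,\cdot)$ is thus continuous and injective, so its image is an open interval. At each point of this interval, \eqref{eq:incr} gives
\[
|\pa_\theta^k(\Theta_{n+1}-\Theta_n)|\le k!\,(2/r_n)^ke_n,
\]
which is summable in $n$ for every $k$. So $\Theta(x,\cdot)$ is $C^\infty$ on the interval, and its derivative is at least $m/2$ by (b). Thus $\theta_\infty=Q$.
\end{proof}

We turn to Theorem~\ref{thm:nowhere}. Its proof uses the two-constants theorem \cite[Chapter~4]{Ra} twice, once in each variable. We need it in the following form. Let $\Omega$ be a bounded connected open set, and let $E,F\subset\Omega$ be compact, with $E$ non-polar. Then there is $\omega>0$ such that, for every holomorphic $\varphi$ on $\Omega$ and every $\eta\in(0,1]$,
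\begin{equation}\label{eq:two}
\sup_\Omega|\varphi|\le M\ \text{ and }\ \sup_E|\varphi|\le\eta M\qquad\Longrightarrow\qquad\sup_F|\varphi|\le\eta^\omega M.
\end{equation}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:nowhere}}]
For an interval $J=[a-\ell,a+\ell]\subset I$ with rational endpoints, put
\[
c_j(x):=\frac1\pi\int_{-\pi}^{\pi}Q(x,a+\ell\cos s)\cos(js)\,ds,\qquad j\ge0.
\]
These functions are holomorphic and uniformly bounded in $\cU$. If $Q(x,\cdot)$ is real-analytic on $J$, then $c_j(x)$ decays exponentially in $j$. So the set in question is covered by the countably many compact sets
\[
E_{J,k}:=\{x\in[0,x_1]:\ |c_j(x)|\le ke^{-j/k}\text{ for all }j\},\qquad k=1,2,\dots
\]
A countable union of compact polar sets is polar. It therefore suffices to get a contradiction from the assumption that some $E_{J,k}$ is non-polar.

Apply \eqref{eq:two} with $E=E_{J,k}$ and with $F$ a small closed disc $\{|x|\le r\}$. We get $|c_j(x)|\le Ce^{-cj}$ on $F$, for some $c>0$. The cosine series of $Q(x,a+\ell\cos s)$ then converges and is bounded for $|\Im s|\le c/2$. Near $s=\pi/2$, the variable $s$ is a holomorphic function of $\tau=a+\ell\cos s$. Hence $Q$ extends to a bounded holomorphic function on $\{|x|<r\}\times\{|\tau-a|<r'\}$ for some $r'>0$. Together with \eqref{eq:Taylor}, this gives a constant $C$ such that
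\begin{equation}\label{eq:both}
|Q_n(\tau)|\le C^n\qquad\text{if }\tau\in\R\ \text{ or }\ |\tau-a|<r'.
\end{equation}

Now take $n=2dL^{d-1}$. By Proposition~\ref{prop:top}, there is a polynomial $\varphi$ with
\[
\varphi(e^{-i\tau})=e^{-iL^d\tau}Q_n(\tau),\qquad|\varphi(0)|\ge1.
\]
By \eqref{eq:both} and the maximum principle, $|\varphi|\le C^n$ in the unit disc. Let $E$ be the image of the disc $|\tau-a+ir'/2|\le r'/4$ under $\tau\mapsto e^{-i\tau}$. This is a non-polar compact subset of the open unit disc, and it does not depend on $L$. By \eqref{eq:both}, $|\varphi|\le C^ne^{-r'L^d/4}$ on $E$. A second application of \eqref{eq:two} yields
\[
1\le|\varphi(0)|\le C^{2dL^{d-1}}e^{-\omega r'L^d/4},
\]
which is false for large $L$.
\end{proof}

\section{The planar model up to the critical point}\label{sec:planar}

Here we prove Proposition~\ref{prop:planar}. Fix $0<x_0<x_c$; then $m(x_0)>0$ \cite{Ya}. The contour weights are no longer small, so we expand around the zero-field measure, on the scale of large blocks. Throughout, $c$ denotes positive constants that depend only on $x_0$ and may change from line to line.

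Plaquettes are now the edges of the dual square lattice, and contours are its finite connected even subgraphs. Split the dual vertices into $K\times K$ \emph{blocks}, indexed by $\Z^2$. For a finite subgraph $H$ of the dual lattice, let
\[
\mathcal Z(H):=\sum_{S\subset H\text{ even}}x_0^{|S|},
\]
and let $\Prob_H$ be the corresponding probability measure on even subgraphs $S$.

\begin{lemma}\label{lem:KW}
For large $K$ one can write $\log\mathcal Z(H)=\sum_Y\Phi_H(Y)$, where $Y$ runs over finite connected sets of blocks. The real number $\Phi_H(Y)$ depends only on the subgraph of $H$ induced by the vertices of $Y$, in a way invariant under translations by $K\Z^2$, and
\[
|\Phi_H(Y)|\le e^{-cK|Y|}\qquad\text{if }|Y|\ge5.
\]
\end{lemma}

\begin{proof}
The Kac--Ward formula states that $\mathcal Z(H)^2=\det(1-x_0T_H)$; see \cite{KLM}. The matrix $T_H$ is indexed by oriented edges. Its entry is $e^{i\alpha/2}$ if the second edge continues the first without backtracking, turning by the angle $\alpha$, and is $0$ otherwise.

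We recall the bound $\|T_H\|\le\sqrt2+1=x_c^{-1}$ from \cite{KLM}. The matrix $T_H$ is a compression of the one for the full lattice. Up to permutations, the latter is a direct sum of $4\times4$ circulant matrices with eigenvalues $1\pm\sqrt2$. Consequently
\[
\log\mathcal Z(H)=-\frac12\sum_{n\ge1}\frac{x_0^n}n\operatorname{tr}T_H^n.
\]

Write each trace as a sum over closed walks, and let $\Phi_H(Y)$ collect the walks whose set of visited blocks is exactly $Y$. For fixed $n$, their contribution to the trace is $\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}\operatorname{tr}T_{H[Y']}^n$, where $H[Y']$ is the induced subgraph. Its modulus is at most $2^{|Y|}\cdot4K^2|Y|\,x_c^{-n}$. Any $K$ consecutive vertices of a walk lie in at most four blocks, so the contribution vanishes unless $|Y|\le4\lceil n/K\rceil$. For $|Y|\ge5$ this forces $n\ge K|Y|/20$. Summing over such $n$ gives the bound.
\end{proof}

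Call a block \emph{bad} if it meets a component of $S$ of $\ell^\infty$-diameter at least $K$.

\begin{lemma}\label{lem:bad}
For large $K$, every $H$ and every finite set $X$ of blocks,
\[
\Prob_H(\text{all blocks of }X\text{ are bad})\le e^{-cK|X|}.
\]
\end{lemma}

\begin{proof}
By \cite{GJ}, $S$ can be sampled as a uniform even subgraph of a random-cluster configuration on $H$ with $q=2$ and $p=2x_0/(1+x_0)$. This $p$ is below the critical value $\sqrt2/(1+\sqrt2)$ \cite{BD}. For such $p$, the wired measure in a box of radius $R$ connects the centre to the boundary with probability at most $e^{-cR}$ \cite[Theorem~1.2]{DRT}.

If a block is bad, one of its vertices is connected to distance $\lfloor K/2\rfloor$ in the random-cluster configuration. This event depends only on the edges in the surrounding $3\times3$ square of blocks. By monotonicity, its conditional probability given all other edges is at most $K^2e^{-cK}$. Finally, $X$ contains at least $|X|/9$ blocks whose $3\times3$ squares are disjoint.
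\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:planar}}]
Take $K$ large, and set
\[
y:=x_0e^{1/K^2},\qquad\rho:=K^{-2}e^{-K}.
\]
A weight in $B$ has the form $w(\gamma)=x_0^{|\gamma|}(1+u(\gamma))$ with $|u(\gamma)|\le\rho e^{|\gamma|/K^2}$. Let $\Lambda$ be a discrete domain, and let $G$ be the graph formed by the sides of the squares $\square_v$, $v\in\Lambda$. Since the complement of $\Lambda$ is connected, the even subgraphs of $G$ are exactly the sets $\pa A$ with $A\subset\Lambda$. Therefore
\begin{equation}\label{eq:expand}
\frac{\Xi_\Lambda(w)}{\Xi_\Lambda(w^{x_0})}=\sum_\Gamma u(\Gamma)P(\Gamma),\qquad u(\Gamma):=\prod_{\gamma\in\Gamma}u(\gamma).
\end{equation}
The sum is over compatible families in $\Lambda$, and $P(\Gamma)$ is the $\Prob_G$-probability that all contours of $\Gamma$ are components of $S$.

\smallskip
\emph{Polymer representation.} Let $[\Gamma]$ be the set of blocks met by $\Gamma$, let $|\Gamma|$ be the total number of its edges, and let $G\setminus\Gamma$ be $G$ with the vertices of $\Gamma$ deleted. Then
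\[
P(\Gamma)=x_0^{|\Gamma|}\,\frac{\mathcal Z(G\setminus\Gamma)}{\mathcal Z(G)}=\widetilde P(\Gamma)\prod_{|Y|\ge5}e^{U_Y(\Gamma)},
\]
where
\[
U_Y(\Gamma):=\Phi_{G\setminus\Gamma}(Y)-\Phi_G(Y),\qquad\widetilde P(\Gamma):=x_0^{|\Gamma|}\prod_{|Y|\le4}e^{U_Y(\Gamma)}.
\]
The number $U_Y(\Gamma)$ depends only on the contours that meet $Y$, and vanishes if there are none. The number of connected sets of $k$ blocks containing a given block grows at most exponentially in $k$. Hence Lemma~\ref{lem:KW} gives, for large $K$,
\begin{equation}\label{eq:Ptilde}
\widetilde P(\Gamma)\le2^{|[\Gamma]|}P(\Gamma),\qquad|e^{U_Y(\Gamma)}-1|\le e^{-cK|Y|}\quad\text{for }|Y|\ge5.
\end{equation}

For $|Y|\ge5$, write $e^{U_Y}=1+(e^{U_Y}-1)$ and expand the product. This turns \eqref{eq:expand} into a sum over pairs $(\Gamma,\mathcal Y)$, where $\mathcal Y$ is a collection of connected sets of at least five blocks, each meeting $[\Gamma]$. The \emph{support} of the pair is $[\Gamma]\cup\bigcup_{Y\in\mathcal Y}Y$.

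Declare two blocks adjacent if their $\ell^1$-distance is at most $3$, and call the connected sets of this graph \emph{polymers}. A set $Y$ with $|Y|\le4$ cannot meet two different components of the support in this graph. So each term factorizes over these components, and \eqref{eq:expand} is the partition function of polymers with activities
\[
\zeta_\Lambda(X):=\sum_{(\Gamma,\mathcal Y)\text{ with support }X}u(\Gamma)\,\widetilde P(\Gamma)\prod_{Y\in\mathcal Y}\bigl(e^{U_Y(\Gamma)}-1\bigr).
\]

\smallskip
\emph{The activities are small.} Fix a set $X'$ of blocks, and consider families with $[\Gamma]=X'$. They have $|\Gamma|\le2K^2|X'|$, so $|u(\Gamma)|\le e^{2|X'|}\rho^{\#\Gamma}$, where $\#\Gamma$ is the number of contours. Given $S$, let $X''$ be the set of bad blocks in $X'$. A component of diameter less than $K$ meets at most four blocks. So a family $\Gamma$ of components of $S$ with $[\Gamma]=X'$ has $\#\Gamma\ge|X'\setminus X''|/4$. At most $K^2|X'|$ components of $S$ lie in $X'$. The sum of $\rho^{\#\Gamma}$ over such families is therefore at most
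\[
e^{-K|X'\setminus X''|/4}\,(1+K^{-2})^{K^2|X'|}.
\]
Taking expectations and using Lemma~\ref{lem:bad}, we obtain for large $K$
\begin{equation}\label{eq:marked}
\sum_{[\Gamma]=X'}|u(\Gamma)|\,P(\Gamma)\le e^{3|X'|}\sum_{X''\subset X'}e^{-K|X'\setminus X''|/4}e^{-cK|X''|}\le e^{-cK|X'|}.
\end{equation}

Next, fix $\Gamma$ with $[\Gamma]=X'\subset X$. If the support is $X$, then $\mathcal Y$ covers $X\setminus X'$. By \eqref{eq:Ptilde}, the sum over such $\mathcal Y$ of $\prod_{Y\in\mathcal Y}|e^{U_Y}-1|$ is at most
\[
e^{-cK|X\setminus X'|/2}\prod_{Y\subset X,\ |Y|\ge5}\bigl(1+e^{-cK|Y|/2}\bigr)\le2^{|X|}e^{-cK|X\setminus X'|/2}.
\]
Combining this with \eqref{eq:Ptilde} and \eqref{eq:marked}, and summing over $X'\subset X$, we find that $|\zeta_\Lambda(X)|\le e^{-cK|X|}$. We now fix $K$ large enough for the cluster expansion to apply. In particular, $\Xi_\Lambda$ has no zeros in $B$.

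\smallskip
\emph{The boundary term.} The activity $\zeta_\Lambda(X)$ depends only on the part of $G$ within three blocks of $X$. Suppose that the neighbourhood of $X$ of width four blocks does not meet $\pa\Lambda$. Then either $X$ lies outside $\Lambda$ and $\zeta_\Lambda(X)=0$, or $X$ lies inside $\Lambda$ and $\zeta_\Lambda(X)$ equals a bulk value $\zeta(X)$. This bulk value does not depend on $\Lambda$, is invariant under translations of the block lattice, and obeys the same bound.

Define $g(w)-g(w^{x_0})$ to be $K^{-2}$ times the sum of $\psi(\mathcal C)$, computed with the activities $\zeta$, over clusters modulo these translations. By \eqref{eq:KP}, it is bounded on $B$. Also by \eqref{eq:KP}, the clusters that come within four blocks of $\pa\Lambda$ contribute $O(|\pa\Lambda|)$, both for $\zeta_\Lambda$ and for $\zeta$. The number of blocks inside $\Lambda$ is $K^{-2}|\Lambda|+O(|\pa\Lambda|)$. Hence
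\[
\log\Xi_\Lambda(w)-\log\Xi_\Lambda(w^{x_0})=|\Lambda|\,(g(w)-g(w^{x_0}))+O(|\pa\Lambda|)
\]
uniformly on $B$, and Remark~\ref{rem:reg}(ii) completes the proof.
\end{proof}

\section{Explicit computations at zero temperature}\label{sec:explicit}

It remains to prove Proposition~\ref{prop:top}. Since the function $D$ in \eqref{eq:iso} is strictly superadditive, the highest frequency at a given order can only come from a single droplet.

To make this precise, let $\cA$ be the space of formal series $\sum_{n\ge1}x^na_n(\theta)$ in which $a_n$ is a trigonometric polynomial of degree at most $D(n)$. Let $\cA_0\subset\cA$ be the subspace in which all these degrees are strictly less than $D(n)$. Both spaces are preserved by $\pa_\theta$, by $\theta\mapsto-\theta$ and by complex conjugation. As $D(n)+D(n')<D(n+n')$ for $n,n'>0$, we have
\begin{equation}\label{eq:ideal}
\cA\cdot\cA\subset\cA_0.
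\end{equation}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:top}}]
By \eqref{eq:iso}, $Z_\Lambda(x,e^{\pm i\theta})\in1+\cA$ for every finite $\Lambda$. By \eqref{eq:W} and \eqref{eq:ideal}, the Taylor series of $W_\gamma$ at $x=0$ therefore satisfies
\begin{equation}\label{eq:Wtop}
W_\gamma(x,e^{i\theta})\in x^{|\gamma|}e^{i|A_\gamma|\theta}+\cA_0.
\end{equation}

For small $x>0$ and real $\theta$, the boundary value $f(x,e^{i\theta})$ is given by the cluster expansion \eqref{eq:g} with $w=W(x,e^{i\theta})$; see \eqref{eq:f=g}. By Lemma~\ref{lem:W}(ii), the clusters of total size larger than $k$ contribute $O((x/y)^{k+1})$. There are finitely many other clusters modulo translations. Each of them contributes a function holomorphic in a neighbourhood of $x=0$ that does not depend on the real number $\theta$. Thus $f(x,e^{i\theta})$ has an asymptotic expansion in powers of $x$, uniformly in $\theta\in\R$.

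By \eqref{eq:ideal} and \eqref{eq:Wtop}, clusters of two or more contours contribute to $\cA_0$. So the expansion $\phi(x,\theta)$ of $2\Im f(x,e^{i\theta})$ satisfies
\begin{equation}\label{eq:phi}
\phi(x,\theta)\in2\sum_\gamma x^{|\gamma|}\sin(|A_\gamma|\theta)+\cA_0,
\end{equation}
where the sum is over contours modulo translations.

For small $x\ge0$, the quantile solves $Q=\tau+2\Im f(x,e^{iQ})$. Comparing asymptotic expansions, we obtain the identity of formal series
\[
Q-\tau=\phi(x,\tau)+\sum_{j\ge1}\frac1{j!}\,\pa_\theta^j\phi(x,\tau)\,(Q-\tau)^j.
\]
The coefficient of $x^n$ on the right involves only the $Q_k$ with $k<n$. By induction, $Q-\tau\in\cA$, and then $Q-\tau-\phi\in\cA_0$ by \eqref{eq:ideal}.

Let $n=2dL^{d-1}$. By \eqref{eq:phi}, the coefficient of $e^{iL^d\tau}$ in $Q_n$ equals $-i$ times the number of contours, modulo translations, with $|\gamma|=n$ and $|A_\gamma|=L^d$. The boundary of a cube of side $L$ is such a contour.
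\end{proof}

\begin{rem}
For $d=2$, the classical expansion $f=x^4z+2x^6z^2+x^8(z^4+6z^3-\frac52z^2)+\dots$ gives
\[
Q(x,\tau)=\tau+2x^4\sin\tau+4x^6\sin2\tau+x^8(2\sin4\tau+12\sin3\tau-3\sin2\tau)+\dots
\]
The terms $2x^4\sin\tau$ and $2x^8\sin4\tau$ come from the squares of sides $1$ and $2$. In general, the square of side $L$ contributes $2x^{4L}\sin(L^2\tau)$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{An} A.~F. Andreev, \emph{Singularity of thermodynamic quantities at a first order phase transition point}, Soviet Phys. JETP \textbf{18} (1964), 1415--1416.

\bibitem{AJJMM} M.~Assis, J.~L. Jacobsen, I.~Jensen, J.-M. Maillard and B.~M. McCoy, \emph{Analyticity of the Ising susceptibility: an interpretation}, arXiv:1705.02541.

\bibitem{BD} V.~Beffara and H.~Duminil-Copin, \emph{The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$}, Probab. Theory Related Fields \textbf{153} (2012), 511--542.

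\bibitem{BBCKK} M.~Biskup, C.~Borgs, J.~T. Chayes, L.~J. Kleinwaks and R.~Koteck\'y, \emph{Partition function zeros at first-order phase transitions: a general analysis}, Comm. Math. Phys. \textbf{251} (2004), 79--131.

\bibitem{BLR} P.~Bleher, M.~Lyubich and R.~Roeder, \emph{Lee--Yang zeros for the DHL and 2D rational dynamics, I. Foliation of the physical cylinder}, J. Math. Pures Appl. \textbf{107} (2017), 491--590.

\bibitem{CGN} F.~Camia, C.~Garban and C.~M. Newman, \emph{Planar Ising magnetization field II. Properties of the critical and near-critical scaling limits}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{52} (2016), 146--161.

\bibitem{CHI} D.~Chelkak, C.~Hongler and K.~Izyurov, \emph{Conformal invariance of spin correlations in the planar Ising model}, Ann. of Math. \textbf{181} (2015), 1087--1138.

\bibitem{CI} D.~Chelkak and K.~Izyurov, \emph{Holomorphic spinor observables in the critical Ising model}, Comm. Math. Phys. \textbf{322} (2013), 303--332.

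\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion, \emph{Sharp phase transition for random-cluster and Potts models via decision trees}, Ann. of Math. \textbf{189} (2019), 75--99.

\bibitem{Fi} M.~E. Fisher, \emph{The theory of condensation and the critical point}, Physics \textbf{3} (1967), 255--283.

\bibitem{FZ} P.~Fonseca and A.~Zamolodchikov, \emph{Ising field theory in a magnetic field: analytic properties of the free energy}, J. Stat. Phys. \textbf{110} (2003), 527--590.

\bibitem{FP} S.~Friedli and C.-E. Pfister, \emph{On the singularity of the free energy at a first order phase transition}, Comm. Math. Phys. \textbf{245} (2004), 69--103.

\bibitem{FV} S.~Friedli and Y.~Velenik, \emph{Statistical mechanics of lattice systems}, Cambridge University Press, 2017.

\bibitem{GJ} G.~Grimmett and S.~Janson, \emph{Random even graphs}, Electron. J. Combin. \textbf{16} (2009), R46.

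\bibitem{Is} S.~N. Isakov, \emph{Nonanalytic features of the first order phase transition in the Ising model}, Comm. Math. Phys. \textbf{95} (1984), 427--443.

\bibitem{KLM} W.~Kager, M.~Lis and R.~Meester, \emph{The signed loop approach to the Ising model: foundations and critical point}, J. Stat. Phys. \textbf{152} (2013), 353--387.

\bibitem{KP} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. \textbf{103} (1986), 491--498.

\bibitem{La} J.~S. Langer, \emph{Theory of the condensation point}, Ann. Physics \textbf{41} (1967), 108--157.

\bibitem{LY} T.~D. Lee and C.~N. Yang, \emph{Statistical theory of equations of state and phase transitions. II. Lattice gas and Ising model}, Phys. Rev. \textbf{87} (1952), 410--419.

\bibitem{LT1} R.~Luo and J.~Tian, \emph{Droplets obstruct Onsager-type solutions of the Ising model in a magnetic field}, arXiv:2610.20569.

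\bibitem{LT2} R.~Luo and J.~Tian, \emph{Galois conjugation, droplet growth, and the differential transcendence of the Ising model in nonzero field}, arXiv:2611.08033.

\bibitem{Ott} S.~Ott, \emph{Weak mixing and analyticity of the pressure in the Ising model}, Comm. Math. Phys. \textbf{377} (2020), 675--696.

\bibitem{PO} T.~Prellberg and A.~L. Owczarek, \emph{On the asymptotics of the finite-perimeter partition function of two-dimensional lattice vesicles}, Comm. Math. Phys. \textbf{201} (1999), 493--505.

\bibitem{Ra} T.~Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem{Si} J.~Siciak, \emph{Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\C^n$}, Ann. Polon. Math. \textbf{22} (1969), 145--171.

\bibitem{Ya} C.~N. Yang, \emph{The spontaneous magnetization of a two-dimensional Ising model}, Phys. Rev. \textbf{85} (1952), 808--816.

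\end{thebibliography}

\end{document}
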